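\documentclass[aps,prl,reprint,groupedaddress]{revtex4-1}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\begin{document}

\title{Fermi-Pasta-Ulam recurrence of cnoidal waves: a proof for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Fermi-Pasta-Ulam (FPU) recurrence for the modulationally unstable cnoidal wave of the focusing nonlinear Schr\"odinger equation, including its condensate limit. The perturbation is any function of small size $\varepsilon$ in the energy norm, its period is any fixed multiple of the wave period, and the number of unstable modes is arbitrary. For all times the solution stays within $O(\sqrt\varepsilon)$ of the family of exact multi-breathers. It is close to the original wave, up to phase and translation, except during a fraction $O(1/\ln\varepsilon^{-1})$ of the time, and this order is sharp. Recurrence also holds for all data near any multi-breather, where the perturbation of the wave is not small. For generic perturbations we find the solution explicitly, with error $O(\sqrt\varepsilon(1+t))$. This gives the recurrence times, the phase shifts and the delays which the modes cause each other. The proof uses Darboux involutions that turn a growing mode into a decaying one, so that an auxiliary solution never leaves the linear stage of the instability.
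\end{abstract}

\maketitle

\textbf{1.} In 1955 Fermi, Pasta and Ulam reported that a weakly nonlinear chain, instead of sharing its energy among all modes, comes back almost to its initial state \cite{FPU}. The search for an explanation led to solitons \cite{ZK} and to the inverse scattering transform. In the focusing nonlinear Schr\"odinger equation (NLSE)
\begin{equation}
i\psi_t+\psi_{xx}+2|\psi|^2\psi=0, \label{NLS}
\end{equation}
integrated by Zakharov and Shabat \cite{ZS}, a similar phenomenon accompanies the modulation instability (MI). A weakly modulated condensate develops high peaks and then flattens again, as has been observed in optics \cite{VS,Pier}.

Kuznetsov \cite{Kuz} conjectured that the recurrence persists for the cnoidal wave, a lattice of overlapping solitons which is also unstable \cite{KS}. His argument was qualitative. Soliton collisions are elastic, so the lattice should be restored up to shifts in phase and position.

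For the condensate the theory has since gone much further. Grinevich and Santini \cite{GS1,GS2} used the finite-gap method to express the recurrence through the initial data, for generic periodic perturbations and any finite number of unstable modes. Their results are leading-order asymptotics, in which the infinitely many gaps of the stable modes are closed as an approximation. We know of no proof that controls the error. For the cnoidal wave, rogue waves and multi-breathers have been constructed as exact solutions \cite{CP,FLT}. Such solutions describe single excursions from special data, and on the condensate they are known to be unstable \cite{AFM,GS3}. Inverse scattering on an elliptic background has been developed recently for the infinite line \cite{Grava}. Periodicity matters here. Localized perturbations of the condensate produce an expanding oscillatory region \cite{BM}, and simulations of cnoidal waves in very long boxes show integrable turbulence \cite{AZ}.

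The aim of this paper is to prove the recurrence in the periodic problem, for the cnoidal wave and the condensate together, for every small perturbation and for unlimited time. We also extend the formulas of Grinevich and Santini to the cnoidal wave and supply them with an error bound. The results are Theorems 1 and 2 of Section 5.

Three known ideas enter the proof. Darboux transformations at complex double points generate homoclinic orbits \cite{EFM,LM}. At a band edge they act isospectrally, as is classical for Hill's operator \cite{McK}. They can also carry a stability estimate from one solution to another \cite{MP}. The new step is to apply them again and again along the perturbed solution. Each time a mode has grown to the level $\sqrt\varepsilon$, we replace it by a decaying one, and an exact identity controls the replacement.

\vspace{0.2cm}

\textbf{2.} We consider Eq.~(\ref{NLS}) on a circle of length $L$ and write $\|\cdot\|$ for the $H^1$ norm on $[0,L]$. The Cauchy problem is globally well posed in this norm, and the flow over unit time is Lipschitz on bounded sets. Up to scaling, the cnoidal wave is $e^{i\omega t}u(x)$ with
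\[
u=\mathrm{dn}(x,k),\quad \omega=1+k'^2,\quad k'=\sqrt{1-k^2},
\]
where $0\le k<1$. It satisfies
\begin{equation}
u'^2=(1-u^2)(u^2-k'^2),\quad u(x+K)=k'/u(x). \label{dn}
\end{equation}
Here and below $K,E$ are the complete elliptic integrals. The second relation shows that the average $\langle u^2\rangle=E/K$ is at least $k'$, strictly so for $k>0$.

For $k>0$ we take $L=2nK$ with $n\ge2$ and put $N=n-1$. For the condensate, $k=0$ and $K=\pi/2$, we take any $L>\pi$ that is not a multiple of $\pi$, and $N$ is the integer part of $L/\pi$. Constants denoted by $C$ or implied by $O(\cdot)$ depend only on $k$ and $L$ unless stated otherwise.

From now on the factor $e^{i\omega t}$ is removed from $\psi$, so that $u$ is stationary. The equation is then the compatibility condition of $\varphi_x=U\varphi$, $\varphi_t=V\varphi$, where
\begin{gather*}
U=\begin{pmatrix} z&\psi\\ -\bar\psi&-z\end{pmatrix},\quad
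V=i\begin{pmatrix} V_0&\psi_x+2z\psi\\ \bar\psi_x-2z\bar\psi&-V_0\end{pmatrix},
\end{gather*}
and $V_0=2z^2+|\psi|^2-\omega/2$. A symmetry $g=(\theta,s)\in\mathbb R^2$ acts by $g\psi=e^{i\theta}\psi(x+s)$ and $g\varphi=e^{i\theta\sigma_3/2}\varphi(x+s)$. The set of all waves $gu$ is denoted by $\mathcal O$.

Let $M(z)$ be the monodromy matrix of the $x$-equation on $[0,L]$. Its trace $\Delta(z)$ is conserved. For smooth $\psi$, the expansion of $\Delta$ at large $z$ determines the integrals \cite{FT}
\[
\mathcal N=\int|\psi|^2dx,\quad \mathcal E=\int(|\psi_x|^2+\omega|\psi|^2-|\psi|^4)dx .
\]
All integrals over $x$ are taken on $[0,L]$.

For $\psi=u$ we parametrize the band on the positive $z$ axis by an angle $0<\chi<\pi$:
\begin{equation}
z=\tfrac12|1-k'e^{i\chi}|,\qquad \gamma=2k'\sin\chi . \label{par}
\end{equation}
Then $V_0=\alpha\equiv u^2-k'\cos\chi$, and (\ref{dn}) gives $4z^2u^2-u'^2=\alpha^2+\gamma^2/4$. Thus $V$ has the eigenvalues $\pm\gamma/2$. Since $V_x=[U,V]$, the $x$-equation has a solution $f=(p,q)^T$ with $Vf=\gamma f/2$. As $U$ is real and $V$ is imaginary, $\bar f$ is a second solution and $V\bar f=-\gamma\bar f/2$. The eigenvector relation fixes $q/p$, and the constancy of $\det(f,\bar f)$ allows the normalization $p(0)>0$,
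\begin{equation}
\begin{gathered}
|p|^2=2zu+u',\qquad |q|^2=2zu-u',\\
p\bar q=k'e^{i\chi}-u^2 .
\end{gathered}\label{pq}
\end{equation}
In particular, $|f|^2=4zu$ and $\det(f,\bar f)=i\gamma$.

The $x$-equation gives $(\arg p)'=-\gamma u/(2|p|^2)$ and $(\arg q)'=-\gamma u/(2|q|^2)$. Hence $f(x+2K)=e^{-2iK\kappa}f(x)$ with
\[
\kappa=\Big\langle\frac{\gamma z u^2}{\alpha^2+\gamma^2/4}\Big\rangle .
\]
Clearly $\kappa\to0$ as $\chi\to\pi$. As $\chi\to0$ we have $\kappa\to\pi/2K$. Indeed, for $k>0$ the integrand tends to two delta functions of weight $\pi/2$ per period, and for $k=0$ it equals $\cos(\chi/2)$. First-order perturbation theory gives $d\kappa/dz=-2\langle\alpha\rangle/\gamma<0$. So for each $j=1,\dots,N$ there is a unique $\chi_j$ with $\kappa_j=\pi j/L$. At the corresponding point $z_j$ we have $M(z_j)=(-1)^j$. These $N$ double points are the unstable modes, with growth rates $\gamma_j$. The index $j$ is dropped when only one mode is involved.

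\vspace{0.2cm}

\textbf{3.} We turn to the linear stage of the MI. Let $\psi=u+v$, $z=z_j+\lambda$ and $F=(f,\bar f)$. The product $pq$ has the Bloch multiplier $e^{-4iK\kappa}\ne1$, so $\int pq\,dx=0$. Variation of constants then gives, for $Y=(-1)^jF(0)^{-1}MF(0)$,
\begin{equation}
Y=1+\frac1{i\gamma}\begin{pmatrix} a^0-2A\lambda&a\\ -b&2A\lambda-a^0\end{pmatrix}+\dots \label{Y}
\end{equation}
The remainder is $O((\|v\|+|\lambda|)^2)$, and
\begin{equation}
\begin{gathered}
a=\int(v\bar q^2+\bar v\bar p^2)dx,\quad b=\int(vq^2+\bar vp^2)dx,\\
a^0=\int(v|q|^2+\bar v|p|^2)dx,\quad A=\int\alpha\,dx>0 .
\end{gathered}\label{ab}
\end{equation}
The numbers $a_j$ and $b_j$ are the amplitudes of the growing and the decaying mode.

Let $\|v\|\le\varepsilon$. We have $2-(-1)^j\Delta=\det(Y-1)$, which by (\ref{Y}) equals $[(2A\lambda-a^0)^2-ab]/\gamma^2$ up to cubic terms. By Rouch\'e's theorem this function has exactly two zeros $\zeta_j,\zeta_j'$ near $z_j$, and both are $z_j+O(\varepsilon)$. For $\lambda=O(\varepsilon)$,
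\begin{equation}
2-(-1)^j\Delta=\frac{4A^2}{\gamma^2}(z-\zeta)(z-\zeta')(1+O(\varepsilon)). \label{Delta}
\end{equation}
Comparing the two expressions, we find for the gap $h_j=\zeta_j-\zeta_j'$
\begin{equation}
h_j^2=a_jb_j/A_j^2+O(\varepsilon^3). \label{gap}
\end{equation}

All the remaining modes are controlled by the energy. For $v=v_1+iv_2$ we have $\mathcal E(u+v)-\mathcal E(u)=Q(v)+O(\|v\|^3)$, where
\begin{gather*}
Q=\int(v_1L_+v_1+v_2L_-v_2)dx,\\
L_+=-\partial_x^2+\omega-6u^2,\quad L_-=-\partial_x^2+\omega-2u^2 .
\end{gather*}

\textit{Lemma 1. If $\int u'v_1dx=\int uv_2dx=0$, then}
\[
\|v\|^2\le CQ(v)+C'\Big[\Big(\int uv_1dx\Big)^2+\sum_j(|a_j|^2+|b_j|^2)\Big].
\]

\textit{Proof.} Since $L_-u=0$ and $u>0$, the operator $L_-$ is positive on functions orthogonal to $u$. The operator $L_+$ has exactly $2N+1$ negative eigenvalues, and its kernel is spanned by $u'$. For $k=0$ this is seen from Fourier series. For $k>0$, $L_+$ is the two-gap Lam\'e operator. Zero is the upper edge of its second band, and each of the first two bands contains $n$ eigenvalues of the $L$-periodic problem \cite{MW,Ang}.

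We now list the negative directions. Put $\xi=p^2+q^2$ and $w=p^2-q^2$. The $x$-equation gives
\[
\xi'=2zw,\quad w'=2z\xi+4upq,\quad (pq)'=-uw,
\]
and $Vf=\gamma f/2$ gives $\alpha w+2u'pq=-i\gamma\xi/2$. Hence $L_+w=i\gamma\xi$ and $\int uw\,dx=0$.

Let a tilde refer to one of the functions $f_m,\bar f_m$, and put $G=p\tilde q-q\tilde p$. Then $G'=(z-\tilde z)(p\tilde q+q\tilde p)$, and
\begin{gather*}
\int(w\tilde\xi-\xi\tilde w)dx=2\int G\,(p\tilde q+q\tilde p)dx,\\
\int(zw\tilde\xi+\tilde z\xi\tilde w)dx=\tfrac12\int(\xi\tilde\xi)'dx=0 .
\end{gather*}
The first integral vanishes unless $\tilde f=\bar f$, when it equals $-4i\gamma A$. Therefore
\[
\int w_mL_+w_j\,dx=0,\quad \int\bar w_mL_+w_j\,dx=-2\gamma_j^2A_j\delta_{jm}.
\]

One more direction is a solution $w_0$ of $L_+w_0=u$. It is $L_+$-orthogonal to all $w_j$, and $\int uw_0dx<0$. Indeed, $w_0=-1/4$ for $k=0$. For $k>0$ we take $w_0=-\partial u/\partial\omega$ along the rescaled dn-waves of fixed period. Along this family both $\mathcal N\propto KE$ and $\omega\propto(1+k'^2)K^2$ have positive derivatives in $k$, because $E>k'K$.

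Thus $L_+$ is negative definite on the $(2N+1)$-dimensional span of $w_0$, $\mathrm{Re}\,w_j$, $\mathrm{Im}\,w_j$. It is then nonnegative on the $L_+$-orthogonal complement, given by $\int uv_1dx=\int\xi_jv_1dx=0$, and vanishes there only on multiples of $u'$. Since $\bar a_j+b_j=2\int\xi_jv_1dx$, the form $Q$ is positive on the subspace where the square bracket vanishes. It is coercive there because the spectra of $L_\pm$ are discrete. The subspace has finite codimension, and the lemma follows. $\square$

\vspace{0.2cm}

\textbf{4.} The nonlinear stage is reached by dressing. Let $\varphi=(\varphi^{(1)},\varphi^{(2)})^T$ solve the linear system at $z=\zeta$, $\mathrm{Re}\,\zeta>0$. Put
\[
P=\frac{\varphi\varphi^\dagger}{|\varphi|^2},\qquad \eta=\frac{(-\bar\varphi^{(2)},\bar\varphi^{(1)})^T}{|\varphi|^2}.
\]
The Darboux transformation \cite{MS,TU} is
\begin{equation}
\hat\psi=\psi+4\,\mathrm{Re}\,\zeta\;P_{12},\qquad D(z)=1-\frac{2\,\mathrm{Re}\,\zeta}{z+\bar\zeta}P . \label{DT}
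\end{equation}
The function $\hat\psi$ solves the NLSE, $D(z)$ carries solutions of the linear system for $\psi$ into those for $\hat\psi$, and $\eta$ solves the latter at $z=\zeta$. If $\varphi(x+L)=\pm\varphi(x)$, then $D$ is periodic. In this case $M$ is conjugated by $D$ and $\Delta$ is unchanged.

The following identity is the key to the proof. We write $I[\varphi]=2\int\varphi^{(1)}\varphi^{(2)}dx$.

\textit{Lemma 2. If $\varphi(x+L)=\pm\varphi(x)$, then}
\begin{gather}
M(\zeta)\mp1=\pm W\varphi(0)\det(\varphi(0),\,\cdot\,),\label{Jordan}\\
W=2\,\mathrm{Re}\,\zeta\;I[\eta],\qquad W\,I[\varphi]=\mp\Delta'(\zeta).\label{key}
\end{gather}

\textit{Proof.} The vector $|\varphi|^2\eta$ solves the $x$-equation for $\psi$ at $-\bar\zeta$. Substitution then shows that
\[
\tilde\varphi=\eta+4\,\mathrm{Re}\,\zeta\;\varphi\int_0^x\eta^{(1)}\eta^{(2)}dx
\]
solves it at $\zeta$. We have $\det(\varphi,\tilde\varphi)=1$ and $\tilde\varphi(x+L)=\pm(\tilde\varphi+W\varphi)$, which is (\ref{Jordan}). With $\Phi=(\varphi,\tilde\varphi)$, variation of constants gives $\Delta'(\zeta)=\pm W\int(\Phi^{-1}\sigma_3\Phi)_{21}dx=\mp WI[\varphi]$. $\square$

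By a \textit{state} $X$ we mean a potential together with $N$ eigenfunctions $\varphi_j$, taken at distinct points $\zeta_j$ near $z_j$ and having the multipliers $(-1)^j$. For the moment they are defined up to constant factors. Let $R_j$ be the transformation (\ref{DT}) built from $\varphi_j$, with matrix $D_j$. It replaces $\varphi_j$ by $\eta_j$, and $\varphi_m$ by $D_j(\zeta_m)\varphi_m$ for $m\ne j$.

Each $R_j$ commutes with the NLSE flow. It is an involution, since a second application uses the projector $1-P$. The $R_j$ also commute with each other. Indeed, by Bianchi permutability \cite{TU} the product $D$ of two dressing matrices does not depend on their order. In either order the new $\varphi_j$ spans the image of $D(\zeta_j)$. So $R_S=\prod_{j\in S}R_j$ is defined for every $S\subset\{1,\dots,N\}$. As $H^1$ is an algebra, its potential is a Lipschitz function of $\psi$, $P_j$ and $\zeta_j$ on bounded sets.

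Take now the state $\psi=u$, $\varphi_j=c_jf_j+\bar f_j$, with $c_j\in\mathbb C\cup\{\infty\}$. We denote by $B_S(x;c)$ the potential obtained from it by $R_S$. These are the multi-breathers \cite{FLT}, and they evolve by $c_j\to c_je^{\gamma_jt}$. For one mode,
\[
B=u+\frac{4z\,(cp+\bar p)(\bar c\bar q+q)}{|cp+\bar p|^2+|cq+\bar q|^2},
\]
which at $k=0$ is the Akhmediev breather \cite{AK}. The compact set of all $gB_S(c)$ is denoted by $\mathcal B$.

For $c_j=\infty$, Eqs.~(\ref{dn}), (\ref{pq}) and (\ref{DT}) give
\begin{equation}
\hat\psi=k'e^{i\chi_j}/u=g_ju,\qquad g_j=(\chi_j,K). \label{shift}
\end{equation}
For $c_j=0$ the sign of $\chi_j$ is reversed. We need to know how the Bloch functions transform in the case (\ref{shift}). By its time dependence, the vector $\eta$ built from $f_j$ is proportional to $g_j\bar f_j$. It follows that
\begin{equation}
\begin{gathered}
f(x+K)=\frac{\nu\sqrt{k'}}{u}\,e^{i\chi\sigma_3/2}\begin{pmatrix}-q\\p\end{pmatrix},\\
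\eta=\frac{\nu}{4z\sqrt{k'}}\,g_j\bar f,\qquad \nu^2=-e^{-2iK\kappa}.
\end{gathered}\label{half}
\end{equation}
Here $|\nu|=1$ comes from $|f|^2=4zu$, and $\nu^2$ from applying the first formula twice.

In the same way $D_j(z_m)f_m$ is proportional to $g_jf_m$. By (\ref{pq}), the first component of $(z_m+z_j)D_j(z_m)f_m$ equals $k'(e^{i\chi_m}-e^{i\chi_j})q_m/2u$. The determinant of this matrix is $z_m^2-z_j^2=k'(\cos\chi_j-\cos\chi_m)/2$. Using (\ref{half}), we find that $D_j(z_m)/\sqrt{\det D_j(z_m)}$ maps
\begin{equation}
f_m\to\Lambda_{mj}^{1/2}g_jf_m,\qquad \bar f_m\to\Lambda_{mj}^{-1/2}g_j\bar f_m, \label{map}
\end{equation}
where
\begin{equation}
\Lambda_{mj}=e^{2iK\kappa_m}\frac{\sin\frac12(\chi_m-\chi_j)}{\sin\frac12(\chi_m+\chi_j)},\quad m\ne j. \label{Lmj}
\end{equation}
Note that $0<|\Lambda_{mj}|<1$. We complete this matrix by
\begin{equation}
\Lambda_{jj}=-e^{2iK\kappa_j}\,\frac{2k'z_j}{\gamma_j^2}\,h_j . \label{Ljj}
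\end{equation}

Finally, with $\mathfrak m(c)=\min(|c|,|c|^{-1})$,
\begin{equation}
\frac1C\sum_{j\in S}\mathfrak m(c_j)\le\mathrm{dist}(B_S(c),\mathcal O)\le C\sum_{j\in S}\mathfrak m(c_j). \label{dist}
\end{equation}
The upper bound holds because, by (\ref{shift}) and (\ref{map}), $B_S\in\mathcal O$ when every $c_j$ is $0$ or $\infty$. For the lower bound apply $R_j$ first and use Lemma 2 for the new eigenfunction. This gives $W=2z_jI[c_jf_j+\bar f_j]=-8z_jA_jc_j$, so the norm of $M(z_j)-(-1)^j$ is comparable to $\mathfrak m(c_j)$. The other $R_m$ conjugate $M(z_j)$ by matrices that are bounded together with their inverses. It remains to note that $M$ is Lipschitz in the potential and that $M(z_j)=(-1)^j$ on $\mathcal O$.

\vspace{0.2cm}

\textbf{5.} We can now say what the MI leads to. Let $\psi(0)=u+v$ with $\|v\|\le\varepsilon$, and put
\[
d(t)=\mathrm{dist}(\psi(t),\mathcal O),\quad \delta=\sqrt\varepsilon,\quad \ell=\ln(1/\varepsilon).
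\]

\textit{Theorem 1. For all sufficiently small $\varepsilon$ and every such $v$:}

(i) \textit{$\mathrm{dist}(\psi(t),\mathcal B)\le C\delta$ for all real $t$.}

(ii) \textit{For every time interval $J$ and $C\delta\le\rho\le1/2$,}
\begin{equation}
\mathrm{mes}\{t\in J:\ d(t)>\rho\}\le C\Big(1+\frac{|J|}{\ell}\Big)\ln\frac1\rho . \label{main}
\end{equation}

(iii) \textit{If $v$ is smooth and $h_j\ne0$, there is an infinite sequence of times $t_i>0$ with $d(t_i)\ge1/C$ and}
\[
t_{i+1}-t_i=\frac2{\gamma_j}\ln\frac1{|h_j|}\,\big(1+O(1/\ell)\big).
\]

Estimate (\ref{main}) is the FPU recurrence. It implies that, for some $\beta=\beta(k,L)>0$, \textit{every} interval of length $\ell$ contains a moment with $d\le\varepsilon^\beta$. Integration over $\rho$ shows that the long-time average of $d$ is at most $C/\ell$. When some $|h_j|$ is of order $\varepsilon$, part (iii) shows that this order cannot be improved. The perturbation of the wave need not be small either.

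\textit{Corollary. There is $\beta'>0$ such that, for small $\varepsilon$, any solution with $\mathrm{dist}(\psi(0),\mathcal B)\le\varepsilon$ satisfies} (i) \textit{and} (ii) \textit{with $\varepsilon$ replaced by $\varepsilon^{\beta'}$.}

So the family $\mathcal B$ is Lyapunov stable, in contrast with the instability of a single Akhmediev breather \cite{AFM,GS3}.

For generic $v$ the whole evolution is explicit. Put $h_j^*=\sqrt{a_jb_j}/A_j$, with either root, and let $\Lambda^*$ be the matrix (\ref{Lmj}), (\ref{Ljj}) with $h_j^*$ in place of $h_j$. Define
\begin{equation}
c_m^*(t)=\frac{a_m}{A_mh_m^*}\,e^{\gamma_mt}\prod_j(\Lambda^*_{mj})^{n_j(t)} . \label{ct}
\end{equation}
The counter $n_j$ starts from zero. It increases by one at each integer time $t\ge1$ at which $|h_j^*c_j^*(t-0)|\ge\delta$. Let $S(t)$ be the set of $j$ with odd $n_j$, and
\begin{equation}
\Psi=e^{i\sum n_j\chi_j}B_{S(t)}\Big(x+K\sum n_j;\,c^*(t)\Big). \label{Psi}
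\end{equation}

\textit{Theorem 2. Fix $\mu>0$. If $|a_j|,|b_j|\ge\mu\varepsilon$ for all $j$ and $\varepsilon\le\varepsilon_0(k,L,\mu)$, then}
\[
\|\psi(t)-\Psi(t)\|\le C_\mu\sqrt\varepsilon\,(1+t),\qquad t\ge0 .
\]

This is informative for $t\ll\varepsilon^{-1/2}$, that is, for any number of recurrences much smaller than $\varepsilon^{-1/2}/\ell$. Mode $j$ makes an excursion when $n_j$ is odd and $|c_j^*|$ passes through $1$. When no mode is excited, (\ref{shift}) shows that
\begin{equation}
\Psi\approx\exp\Big(2i\sum_jl_j\chi_j\Big)\,u(x), \label{phase}
\end{equation}
where $l_j$ counts the completed excursions of mode $j$. The phase thus advances by $2\chi_j$ per excursion. The spatial shift allowed for in \cite{Kuz} is absent at this order, because the half-periods $K$ occur in pairs. Each full cycle of mode $j$ delays mode $m$ by
\[
\frac2{\gamma_m}\ln\left|\frac{\sin\frac12(\chi_m+\chi_j)}{\sin\frac12(\chi_m-\chi_j)}\right| .
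\]
For $N=1$ the time of the first excursion and the recurrence period are
\begin{equation}
T_1=\frac1\gamma\ln\frac{\gamma^2A}{2k'z|a|},\quad
T=\frac2\gamma\ln\frac{\gamma^2A}{2k'z\sqrt{|ab|}} . \label{T}
\end{equation}
At $k=0$ we have $A=2Lz^2$. In the notation of \cite{GS2}, $\chi=2\phi_1$, $|a|=2zL\epsilon|\alpha_1|$ and $|b|=2zL\epsilon|\beta_1|$. Then (\ref{phase}) and (\ref{T}) become exactly the phase shift and the times found by Grinevich and Santini.

\vspace{0.2cm}

\textbf{6.} To prove the theorems, assume first that $v$ is smooth and all $h_j\ne0$. In this section all states are smooth, have the same $\Delta$ as $\psi(0)$, and use the same roots $\zeta_j$. By (\ref{Delta}) and (\ref{key}), $I[\varphi_j]\ne0$. We fix $\varphi_j$ up to sign by the condition $I[\varphi_j]=-4A_j$, and then
\begin{equation}
W_j=-A_jh_j\gamma_j^{-2}\,(1+O(\varepsilon)). \label{W}
\end{equation}
The number $W$ does not change when the pair $\varphi,\tilde\varphi$ is multiplied by a periodic matrix of determinant one. By (\ref{key}), the normalization is therefore preserved by the $t$-equation, and by $\varphi_m\to D_j\varphi_m/\sqrt{\det D_j}$.

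We say that a state is \textit{$r$-close} to $(g,c)$ if $\|\psi-gu\|\le r$ and, for each $j$ and one of the roots $y_j=\sqrt{c_j}$,
\[
\|\varphi_j-g(y_jf_j+y_j^{-1}\bar f_j)\|\le r(|y_j|+|y_j|^{-1}).
\]
Below, $\varepsilon\le r\le r_0$ with a small fixed $r_0$. The first lemma restores the accuracy and prevents errors from accumulating. Put
\[
Z(c)=\sum_j|h_j|\,(|c_j|+|c_j|^{-1}).
\]

\textit{Lemma 3. A state $r$-close to $(g,c)$ is $C(\varepsilon+Z(c))$-close to some $(g',c')$ with $|g'-g|+\sum_j|c_j'/c_j-1|\le Cr$.}

\textit{Proof.} Choose $g'$ near $g$ so as to minimize the $L^2$ distance from $\psi$ to $g'u$. For $k=0$ only the phase is varied. Then $|g'-g|\le Cr$ and $\psi=g'(u+\tilde v)$, where $\|\tilde v\|\le Cr$ and $\tilde v$ satisfies the conditions of Lemma 1. By symmetry we may take $g'$ to be the identity.

By (\ref{Jordan}) and (\ref{W}), the norm of $M(\zeta_j)-(-1)^j$ is comparable to $|h_j|(|c_j|+|c_j|^{-1})$. The off-diagonal entries of (\ref{Y}) then give
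\[
|a_j(\tilde v)|+|b_j(\tilde v)|\le CZ(c)+C(\varepsilon+\|\tilde v\|)^2 .
\]
The state has the same $\mathcal N$ and $\mathcal E$ as $\psi(0)$, and $u$ is a critical point of $\mathcal E$. Hence
\[
\int u\tilde v_1dx=O(\varepsilon+\|\tilde v\|^2),\quad Q(\tilde v)=O(\varepsilon^2+\|\tilde v\|^3).
\]
For small $r_0$, Lemma 1 now yields $r'\equiv\varepsilon+\|\tilde v\|\le C(\varepsilon+Z(c))$.

Next, variation of constants gives $\varphi_j=y_+f+y_-\bar f+O(r'\hat y)$ in $H^1$, where $\hat y=\max|y_\pm|$. The normalization means that $y_+y_-=1+O(r'\hat y^2)$. Put $y'=y_+$ if $|y_+|\ge|y_-|$, and $y'=1/y_-$ otherwise. Then $\varphi_j$ has the required form with $c_j'=y'^2$ and accuracy $Cr'$. Since $r'\le Cr$, comparison of the larger coefficients in the old and new representations gives $c_j'/c_j=1+O(r)$. $\square$

\textit{Lemma 4. Let a state be $r$-close to $(g,c)$.}

(a) \textit{After a time $0\le\tau\le1$ it is $Cr$-close to $(g,\{c_me^{\gamma_m\tau}\})$.}

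(b) \textit{If $|c_j|^{-1}\le r$ and $|h_jc_j|\le r$, its image under $R_j$ is $Cr$-close to $(gg_j,\{\Lambda_{mj}c_m\})$.}

\textit{Proof.} Take $g$ to be the identity.

(a) The flow is Lipschitz, so $\|\psi(\tau)-u\|\le Cr$. Hence $V(\zeta_m)$ differs from its value for $u$ and $z_m$ by $O(r)$ in $L^2$. For solutions of the $x$-equation the $L^2$ and $L^\infty$ norms are comparable. Gronwall's inequality therefore shows that $\varphi_m$ differs in $L^2$ from $y_me^{\gamma_m\tau/2}f_m+y_m^{-1}e^{-\gamma_m\tau/2}\bar f_m$ by $O(r(|y_m|+|y_m|^{-1}))$. The $x$-equation gives the same bound in $H^1$.

(b) Here $\varphi_j=y_j(f_j+O(r))$, so $P_j$ is within $O(r)$ of the projector onto $f_j$. The claims for the potential and for $m\ne j$ follow from (\ref{shift}) and (\ref{map}). For $m=j$, Eq.~(\ref{half}) gives
\[
\eta_j=\frac{\nu}{4z\sqrt{k'}\,y_j}\,\big(g_j\bar f_j+O(r)\big).
\]
This approximation is too rough to compute $I[\eta_j]$, but (\ref{key}) gives it exactly: $I[\eta_j]=W_j/(2\,\mathrm{Re}\,\zeta_j)$. By (\ref{W}), the normalized eigenfunction is $\eta_j$ times a square root of $8z\gamma^2h_j^{-1}(1+O(\varepsilon))$. It thus equals $y^{-1}(g_j\bar f_j+O(r))$ with $y^2=\Lambda_{jj}c_j$. Since $|y|^2\le Cr$, adding the term $y\,g_jf_j$ stays within the allowed error. $\square$

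The last step in the proof of Lemma 3 also shows that the initial state is $C\varepsilon$-close to $(\mathrm{id},c(0))$ for some $c(0)$. For this state $M(\zeta_j)-(-1)^j=O(\varepsilon)$. Comparing (\ref{Jordan}) with (\ref{Y}) and using (\ref{W}), we obtain
\begin{equation}
Z(c(0))\le C\varepsilon,\qquad A_jh_jc_j(0)=a_j+O(\varepsilon^2). \label{init}
\end{equation}

\vspace{0.2cm}

\textbf{7.} We now construct an auxiliary state $X(t)$ that stays near the wave forever. It starts from the initial state and evolves by the NLSE. At each integer time $t\ge1$ we list the indices with $|h_jc_j|\ge\delta$ and apply the corresponding $R_j$ one after another. After each unit time step and each $R_j$ we update $(g,c)$, first by Lemma 4 and then by Lemma 3. The $R_j$ are involutions commuting with each other and with the flow. So the true state is \textit{exactly} $R_{S(t)}X(t)$, where $S(t)$ consists of the indices used an odd number of times.

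We claim that $Z(c)\le C_1\delta$ at all steps, for a suitable $C_1$. While this holds, $X$ is $O(\delta)$-close to $(g,c)$, and each step changes $\ln c_j$ as in Lemma 4 up to an error $O(\delta)$. The constant in this error depends on $C_1$. However, for small $\varepsilon$ the total error per unit time is below $1/\ell$, so the constants in the following estimates do not depend on $C_1$.

All $|\Lambda_{mj}|$ are less than one, and $|\Lambda_{jj}|\le C\varepsilon$. The switching rule therefore keeps $|h_jc_j|\le C\delta$. When $R_j$ is applied, $\delta/C\le|h_jc_j|\le C\delta$. Since $|h_j|\le C\varepsilon$, Lemma 4(b) applies with $r=O(\delta)$, and immediately afterwards
\begin{equation}
\delta/C\le|c_j|\le C\delta . \label{after}
\end{equation}
Before $R_j$ is used again, $|c_j|$ must grow to $\delta/|h_j|\ge1/(C\delta)$. This takes a time of at least $\ell/C$. Hence a time interval of length $\tau$ contains at most $C(1+\tau/\ell)$ transformations in total. As long as $R_j$ itself is not applied, we thus have
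\begin{equation}
\ln\left|\frac{c_j(t+\tau)}{c_j(t)}\right|=\gamma_j\tau+O\Big(1+\frac\tau\ell\Big). \label{growth}
\end{equation}
In particular, $|c_j|$ cannot fall by more than a constant factor below its value at $t=0$ or just after the last $R_j$. At those moments $|h_j/c_j|\le C\delta$, by (\ref{init}) and (\ref{after}). So $Z(c)\le C\delta$ with $C$ independent of $C_1$, and a larger $C_1$ closes the induction.

The Lipschitz property of $R_S$ now gives, for all $t\ge0$,
\begin{equation}
\|\psi(t)-g(t)B_{S(t)}(c(t))\|\le C\delta . \label{approx}
\end{equation}
This is part (i) of Theorem 1.

Suppose that $d(t)>\rho$, where $\rho$ is at least a large multiple of $\delta$. By (\ref{dist}) and (\ref{approx}), $\big|\ln|c_j(t)|\big|\le\ln(C/\rho)$ for some $j$. By (\ref{growth}), between two successive uses of $R_j$ this can hold only on a set of measure $C\ln(1/\rho)$. The interval $J$ meets at most $C(1+|J|/\ell)$ such stretches, which proves (ii).

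By (\ref{growth}), $R_j$ is used infinitely often. In each stretch with $j\in S$, $|c_j|$ grows from $O(\delta)$ to at least $1/(C\delta)$ with bounded jumps of its logarithm. So there is a moment $t_i$ with $\ln|c_j|=O(1)$, and (\ref{dist}) gives $d\ge1/C$ during a time of order one around it. Between $t_i$ and $t_{i+1}=t_i+\tau$ the factor $\Lambda_{jj}$ occurs twice. Thus $\gamma_j\tau+2\ln|h_j|=O(1+\tau/\ell)$, which is (iii).

Negative times are covered by the symmetry $\psi(x,t)\to\bar\psi(x,-t)$, which preserves $\mathcal O$ and $\mathcal B$. To remove the assumptions on $v$, note that $h_j^2$ is a real-analytic function of $v$. By (\ref{gap}) it is not identically zero, so smooth data with all $h_j\ne0$ are dense. The constants in (i) and (ii) do not depend on the data. Both statements pass to the limit by continuity of the flow and Fatou's lemma. Theorem 1 is proved.

For the Corollary, let $B(t)\in\mathcal B$ be a multi-breather with $\|\psi(0)-B(0)\|\le\varepsilon$. Then $\|\psi(t)-B(t)\|\le C\varepsilon e^{Ct}\le C\delta$ up to the time $\tau=\ell/2C$. Each parameter $c_je^{\gamma_jt}$ satisfies $\big|\ln|c_je^{\gamma_jt}|\big|\le\gamma_j\tau/4N$ for a time of at most $\tau/2N$. So at some moment in $[0,\tau]$ none of these inequalities holds. By (\ref{dist}), $d\le\varepsilon^{\beta'}$ at that moment for a suitable $\beta'>0$, and we apply Theorem 1 starting from it.

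It remains to prove Theorem 2, where constants may depend on $\mu$. Let $v$ be smooth. By (\ref{gap}) we can label the roots so that $h_j=h_j^*(1+O(\varepsilon))$. Then (\ref{init}) gives $c_j(0)=c_j^*(0)(1+O(\varepsilon))$. The functions $c^*(t)$ obey the above rules with no errors, so they satisfy the same bounds.

We repeat the construction of $X(t)$, but now apply $R_j$ whenever the counter $n_j$ of (\ref{ct}) increases. While all $|c_j/c_j^*|$ lie between $1/2$ and $2$, Lemmas 3 and 4 apply with $r=O(\delta)$. There are $O(1+t)$ steps up to time $t$, so
\[
\Big|g(t)-\sum_jn_jg_j\Big|+\sum_j\Big|\ln\frac{c_j(t)}{c_j^*(t)}\Big|\le C\delta(1+t).
\]
This keeps the ratios in the stated range for $t\le1/(C\delta)$. The function $gB_S(c)$ is Lipschitz in $g$ and $\ln c$, so (\ref{approx}) proves the theorem for these times. For later times it is trivial, because $\psi$ and $\Psi$ are bounded. Finally, any $v\in H^1$ is a limit of smooth functions with no larger norm and the same $a_j,b_j$. One takes its orthogonal projections onto increasing spaces of smooth functions that contain the representatives of these functionals. This leaves $\Psi$ unchanged and completes the proof.

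\vspace{0.2cm}

\textbf{8.} In conclusion, the recurrence of the cnoidal wave conjectured in \cite{Kuz} holds for all times in the periodic problem. It holds for every small perturbation, and for every initial condition near a multi-breather. The reason is that the solution is at each moment an exact Darboux image of another solution which is still in the linear stage of the MI. For generic small perturbations the recurrence is described by (\ref{ct}) and (\ref{Psi}). In the condensate limit this gives a proof of the recurrence times and phase shift found by Grinevich and Santini.

The results have two limitations. The constants depend on $k$ and $L$, so nothing is claimed for the infinite line or for $L\to\infty$ at fixed $\varepsilon$, the regimes of \cite{BM,AZ}. Also, the accuracy $\sqrt\varepsilon$ is probably not optimal, since the asymptotic theory for one mode on the condensate \cite{GS1} predicts an error of order $\varepsilon$.

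\end{document}
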